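# Upper Maxwellian bounds for the Boltzmann equation with soft potentials and general angular kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Maxwellian upper bound on the initial datum is shown to propagate, uniformly in time, for the spatially homogeneous Boltzmann equation with soft potentials. This includes very soft potentials without cutoff and, for data of finite Fisher information, soft potentials with cutoff. The main tool is a barrier inequality that holds separately for each deviation angle and uses no exponential moments. In the inhomogeneous case it yields Maxwellian bounds conditional only on the local mass, energy and entropy, which answers a question of Imbert, Mouhot and Silvestre.

## 1. Introduction and main result

The density $f(t,x,v)\ge0$ of a dilute gas, with $x\in\mathbb T^d$, $v\in\mathbb R^d$ and $d\ge2$, obeys the Boltzmann equation
$$(\partial_t+v\cdot\nabla_x)f=Q(f).\tag{1}$$
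Our main result concerns the spatially homogeneous problem
$$\partial_tf=Q(f),\qquad f|_{t=0}=f_0.\tag{2}$$
The collision kernel is $B=|v-v_*|^\gamma b(\cos\theta)$. After the usual symmetrization, $b\ge0$ is supported in $\theta\le\pi/2$. We always assume
$$-d<\gamma\le2,\qquad 0<\int_{S^{d-1}}b(\cos\theta)\sin^2\theta\,d\sigma<\infty.\tag{3}$$
Some statements require an angular singularity: for some $s\in(0,1)$ and $c_b>0$,
$$b(\cos\theta)\ge c_b\,\theta^{1-d-2s}\quad\text{for small }\theta.\tag{4}$$

Gamba, Panferov and Villani [GPV] proved that Maxwellian upper bounds propagate in (2) for $0<\gamma\le1$ and a class of integrable $b$. We extend their theorem as follows. Here $I(f)=4\int|\nabla\sqrt f|^2dv$ is the Fisher information, and $\Lambda_b$ is the constant of Theorem 2(iii) below.

**Theorem 1.** *Let $0\le f_0\le M_0=e^{-a_0|v|^2+c_0}$, with $a_0>0$ and $f_0\not\equiv0$. Assume (3) and one of the following:*

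- *(a) $0\le\gamma\le2$;*
- *(b) $d\ge3$, $-2<\gamma<0$ and $I(f_0)<\infty$;*
- *(c) $b$ satisfies (4) and $-2s<\gamma<0$;*
- *(d) $d=3$, $b\simeq\theta^{-2-2s}$ on $(0,\pi/2]$ with $0<s<1$, $\max\{-3,-2-2s\}<\gamma<0$ and $|\gamma|\le2\sqrt{\Lambda_b}$.*

*Then there are $a>0$, $c\in\mathbb R$ and a global weak solution of (2), conserving mass, momentum and energy, such that*
$$f(t,v)\le e^{-a|v|^2+c}\qquad\text{for all }t\ge0\text{ and a.a. }v.$$

In (a) and (b) the angular kernel is arbitrary. The solution is unique among those with a Maxwellian bound when $b$ is integrable (by [MW] for hard potentials, and by Gronwall's lemma in $L^1$ for $\gamma\le0$), and in case (d) (by [FG]). The last condition in (d) is automatic for $\gamma\ge-2$. For the remaining inverse power laws it was checked numerically in [ISV].

Let us compare Theorem 1 with earlier work. The proof in [GPV] first bounds a Gaussian moment, following Bobylev [Bo], and then converts it into a pointwise bound. This scheme was extended to Maxwell molecules in [BG], and to all integrable $b$ with $0\le\gamma\le2$ in [AGT]. For hard potentials without cutoff, Fournier [Fo] propagated Gaussian moments, and [GPT] derives pointwise bounds from exponential moments. For $d=3$ and $-2s\le\gamma<0$, He and Ji [HJ] obtained uniform Gaussian moments and Sobolev bounds, which give a pointwise bound for $t\ge t_0>0$ by interpolation.

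Thus (a) and (c) are largely known, and we include them because the same proof covers them. To our knowledge, no time-uniform Gaussian bound for large data, pointwise or integral, was available in case (b) with cutoff, or in case (d) with $\gamma+2s<0$.

We now fix the notation. Set $\langle v\rangle=(1+|v|^2)^{1/2}$ and
$$c_\theta=\cos\tfrac\theta2,\qquad s_\theta=\sin\tfrac\theta2,\qquad\tau=\tan\tfrac\theta2\in(0,1].$$
With $u=v-v_*$ and a unit vector $\omega\perp u$, the collision rule is
$$v'=v-s_\theta^2u+s_\theta c_\theta|u|\omega,\qquad v'_*=v+v_*-v'.\tag{5}$$
The average over $\omega$ is denoted by $\operatorname{Av}$. Let $\Phi(r)=r^\gamma$ and $d\beta=|S^{d-2}|\,b(\cos\theta)\sin^{d-2}\theta\,d\theta$, so that $0<\int\tau^2d\beta<\infty$. Then
$$Q(f)=\int_0^{\pi/2}\big(Q_\theta^+(f,f)-\nu_ff\big)\,d\beta(\theta),\tag{6}$$
where
$$Q^+_\theta(g,f)(v)=\int\Phi(|u|)\operatorname{Av}\big[g(v'_*)f(v')\big]dv_*,\qquad \nu_g(v)=\int\Phi(|v-w|)g(w)\,dw .$$

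A *weak solution* of (2) satisfies, for all $\varphi\in C^2_c$,
$$\frac d{dt}\int f\varphi\,dv=\frac12\iint ff_*\,\Phi(|u|)\int\Delta_\theta\varphi\,d\beta\,dv\,dv_*,\tag{7}$$
where $\Delta_\theta\varphi=\operatorname{Av}[\varphi'+\varphi'_*-\varphi-\varphi_*]=O(\tau^2|u|^2)$.

A function is *rapidly decaying* if its product with any power of $\langle v\rangle$ is bounded. A *solution* of (1) on $[0,T]$ will mean a rapidly decaying $f\ge0$ of one of two types.

- *Classical:* $f$ is continuous, differentiable in $(t,x)$, twice differentiable in $v$, and satisfies (1) everywhere.
- *Mild:* $b$ is integrable, and $f$ is absolutely continuous and satisfies (1) along almost every characteristic. Inequalities are then understood almost everywhere.

The decay is only a qualitative assumption, and none of our bounds depends on it. By the *hydrodynamic bounds* we mean
$$\int f\,dv\ge\rho_0>0,\qquad\int f\langle v\rangle^2dv\le E_0,\qquad\int f\log f\,dv\le H_0.\tag{8}$$

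The results that we take from the literature are collected in one statement.

**Theorem 2.**

*(i) If $b$ is integrable, $0<\gamma\le2$ and $0\le f_0\le M_0$, then the conservative solution of (2) has a Maxwellian upper bound, with constants depending on $b$.*

*(ii) Let $|\gamma|<2$, $0<s<1$ and $0\le\gamma+2s\le2$. Before symmetrization let $b=s_\theta^{\gamma+2-d}\tau^{-\gamma-2s-1}\tilde b$, with $\tilde b$ smooth and between two positive constants. If a classical solution of (1) satisfies (8) for all $(t,x)$, and $f_0\le C\langle v\rangle^{-p}$ with $p$ large, then $f\le N\langle v\rangle^{-p}$. Here $N$ depends only on $C$, $p$, $B$ and the constants in (8).*

*(iii) There is a constant $\Lambda_b$, the best constant in inequality (1.4) of [ISV], with $\Lambda_b\ge d-2$ for $d\ge3$ and the following property. If $r|\Phi'(r)|\le2\sqrt{\Lambda_b}\,\Phi(r)$, then $I$ is nonincreasing along smooth, positive, rapidly decaying solutions of (2) with kernel $\Phi b$.*

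*(iv) For the kernels of case (d) and rapidly decaying $f_0\ge0$, $f_0\not\equiv0$, problem (2) has a global solution, rapidly decaying on bounded time intervals. For $t>0$ it is positive and smooth, with rapidly decaying derivatives and finite Fisher information.*

*(v) For the same kernels, a weak solution with bounded energy in $L^1([0,T];L^p)$, $p>3/(3+\gamma)$, is determined by its initial datum.*

Part (i) is [AGT, Theorem 3.1], and (ii) is the first part of the main theorem of [IMS]. Parts (iii) and (iv) are from [ISV, Theorems 1.2, 1.6 and 2.1], where the local theory of [HST] is used. Part (v) is [FG, Corollary 1.5].

The core of the paper is a conditional result for the full equation. Let $k_\gamma=0$ for $\gamma\ge0$, and $k_\gamma=d|\gamma|/(d+\gamma)$ for $\gamma<0$.

**Theorem 3.** *Assume (3), and let $f$ be a solution of (1) on $[0,T]$ with $f_0\le M_0$. Suppose that for some $k>k_\gamma$ and all $(t,x)$,*
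$$\int f\,dv\ge\rho_0>0,\qquad\int f\langle v\rangle^kdv\le E_0,\qquad f\le C_0.\tag{9}$$
*Then $f\le e^{-a|v|^2+c}$, where $a>0$ and $c$ depend only on $d,\gamma,k,\rho_0,E_0,C_0,a_0,c_0$. In particular they are independent of $T$ and of $b$.*

The corresponding statement [GPV, Theorem 3] assumes a Gaussian moment bounded uniformly in $(t,x)$. Here the energy suffices as soon as $\gamma>-2d/(d+2)$. The bound $f\le C_0$ can often be removed as well.

**Theorem 4.** *Let $f$ be a solution of (1) on $[0,T]$ with $f_0\le M_0$, satisfying (8) for all $(t,x)$. Suppose that either $0\le\gamma<2$ and (3) holds, or $f$ is classical and $B$ is as in Theorem 2(ii). Then $f\le e^{-a|v|^2+c}$, where $a>0$ and $c$ depend only on $d,B,\rho_0,E_0,H_0,a_0,c_0$.*

Propagation of Gaussian bounds under (8) is among the open questions listed in [IMS], and Theorem 4 settles it in the whole range of that paper. The analogue for the Landau equation is in [CSS]. Recent conditional bounds for (1) have polynomial weights [GHS], or polynomial and stretched exponential weights under a hypothesis in $L^1_vL^\infty_x$ [HJKLP].

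**Remark.** The exponent $a$ is small, and we do not claim that it is optimal. We do not know whether the condition $I(f_0)<\infty$ in (b) can be dropped. Cutoff kernels with $\gamma\le-2$ are covered only conditionally, by Theorem 3.

Barriers were used for this problem in [GPV] and developed in [Si, IMS, GHS]. From [IMS] we borrow the splitting of the collision integral according to which velocity is small, and the use of a large power $q$ in the barrier. Our barrier is essentially $N\langle v\rangle^{-q}e^{-a|v|^2}$. If $f$ lies below it and $a$ is small compared with $N^{-2}$, then the region where $e^{a|v|^2}$ is large contributes little to the integrals of $fe^{a|v|^2}$. The barrier therefore supplies the Gaussian moment that previously had to be bounded in advance.

Section 2 gives time-uniform polynomial moments for (2). Section 3 contains the comparison principle and reduces Theorem 3 to an estimate of the collision operator, which is proved in Section 4. Section 5 provides $L^\infty$ bounds and concludes the proofs of Theorems 4 and 1. Two appendices recall Carleman's representation and an approximation scheme.

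**Convention.** In Propositions 5 and 6, Lemmas 7–9 and Theorem 3, we allow $\Phi(r)=(\kappa^2+r^2)^{\gamma/2}$ with $0\le\kappa\le1$. The estimates are uniform in $\kappa$. We use the elementary bounds
$$\Phi(Lr)\le L^2\Phi(r)\quad(L\ge1),\qquad\int\Phi(|v-w|)\langle w\rangle^{-d-3}dw\le C\langle v\rangle^\gamma,\tag{10}$$
$$\nu_g\le C\|g\|_{L^\infty}^{-\gamma/d}\|g\|_{L^1}^{1+\gamma/d}\qquad(\gamma<0).\tag{11}$$

## 2. Uniform moment estimates

For soft potentials, the usual moment inequalities give linear growth in time [CCL]. Uniform bounds were obtained in [DM, HJ] through convergence to equilibrium. We argue directly, applying a Povzner-type inequality to a family of truncated weights.

We shall need the condition
$$\sup_v\int f(w)|v-w|^{-\mu}dw\le A.\tag{12}$$
For $\mu=0$ it is a bound on the mass. For $\mu=2$ and $d\ge3$, Hardy's inequality applied to $\sqrt f$ gives it with $A=I(f)/(d-2)^2$.

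**Proposition 5.** *Let $\gamma>-3$, and let $f$ be a rapidly decaying weak solution of (2) on $[0,T]$ with mass $\rho>0$ and $f_0\le M_0$. If $\gamma<-2$, assume (12) with $\mu=2$ for all $t$. Then $\int f\langle v\rangle^kdv\le E_k$ for every $k$, where $E_k$ depends only on $k,d,\gamma,\rho,a_0,c_0$ and $A$.*

*Proof.* Fix $n\ge3$. For $R\ge1$ define $\phi=\phi_R$ by
$$\phi''(X)=\min(X,R)^n,\qquad\phi(0)=\phi'(0)=0.$$
Then $\phi''$ is nondecreasing, $\phi''(2X)\le2^n\phi''(X)$, and $\phi(X)\simeq X^2\phi''(X)$, uniformly in $R$. Rapid decay allows us to take $\varphi(v)=\phi(|v|^2)$ in (7). It also ensures that mass and energy are conserved.

Let $X=|v|^2\ge Y=|v_*|^2$ and $z_0=s_\theta^2(X-Y)$. By (5),
$$|v'|^2=X-z_0+\zeta,\qquad|v_*'|^2=Y+z_0-\zeta,\qquad\zeta=2s_\theta c_\theta|u|\,v_*\cdot\omega.$$
Since $\operatorname{Av}\zeta=0$, Taylor's formula gives
$$\Delta_\theta\varphi\le-\int_0^{z_0}\big[\phi'(X-z)-\phi'(Y+z)\big]dz+Cs_\theta^2\,Y|u|^2\phi''(X).$$
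The bracket is nonnegative because $s_\theta^2\le1/2$. If $Y\le X/4$ and $z\le z_0/2$, it is at least $\frac X4\phi''(X/2)$. Also $|u|^2\le4X$. Hence, for some $\eta=\eta(n)\in(0,1/4]$,
$$\Delta_\theta\varphi\le s_\theta^2\,\phi''(X)\big(-cX^2\,1_{Y\le\eta X}+CX|u|^2\,1_{Y>\eta X}\big).$$

Set $y_R=\int f\varphi\,dv$ and $\bar\beta=\int s_\theta^2d\beta$. By the symmetry between $v$ and $v_*$,
$$y_R'\le\bar\beta\int fX^2\phi''(X)\Big[-c\int_{Y\le\eta X}f_*\Phi\,dv_*+\frac CX\int_{\eta X<Y\le X}f_*|u|^2\Phi\,dv_*\Big]dv.$$

For large $X$, the first inner integral is at least $cX^{\gamma/2}$, and the set $\{Y>\eta X\}$ carries mass at most $C/X$. If $\gamma\ge-2$, the second term in the bracket is therefore $O(X^{\gamma/2-1})$. If $\gamma<-2$, write $\gamma=-2-2\vartheta$ with $0<\vartheta<1/2$. Hölder's inequality and (12) then bound that term by $CX^{-2+\vartheta}=o(X^{\gamma/2})$.

Bounded values of $X$ contribute at most a constant. Thus, with constants independent of $R$,
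$$y_R'\le\bar\beta\Big(C-c\int f\varphi\,\langle v\rangle^\gamma dv\Big).\tag{13}$$

Let $Z=\sup\{R^{-2}y_R(t):R\ge1,\ t\le T\}$. This is finite by rapid decay. For $X\ge LR$ and $L\ge1$ we have $\phi_R\le CL^{-n}\phi_{LR}$. So we can fix $L=L(n)$ such that
$$\int_{|v|^2\ge LR}f\varphi\,dv\le CL^{2-n}R^2Z\le\tfrac12R^2Z.$$
On the complementary set, $\langle v\rangle^\gamma\ge(2LR)^{-2}$. Therefore (13) implies
$$y_R'\le\bar\beta\big[C-cR^{-2}\big(y_R-\tfrac12R^2Z\big)\big],$$
and so $y_R\le\max\{y_R(0),\ \tfrac12R^2Z+CR^2\}$.

Since $y_R(0)\le C$, we obtain $Z\le C$. Consequently $\int_{|v|^2\ge R}f\,dv\le CR^{-n}$ for all $R\ge1$. As $n$ is arbitrary, the proposition follows. ∎

## 3. A comparison principle

In the following form of the comparison principle, the barrier inequality is required only when $f$ lies below the barrier.

**Proposition 6.** *Let $f$ be a solution of (1) on $[0,T]$. Let $G(v)$ be continuous, with $G\ge c\langle v\rangle^{-p}$ for some $c,p>0$. Assume that $f_0\le G$, and that $f\le G$ for $v$ outside a measurable set $U$. Assume also that, for some $\delta>0$,*
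$$\int\big(Q_\theta^+(f,f)-XG\,\nu_f\big)d\beta\le-\delta\langle v\rangle^\gamma G\quad\text{on }U\tag{14}$$
*for every $X\in[1,2]$ and every $(t,x)$ at which $f(t,x,\cdot)\le XG$. Then $f\le G$.*

*Proof.* Let $X(t)=\max\{1,\sup_{t'\le t}\|f(t')/G\|_{L^\infty}\}$. We first check that this nondecreasing function is continuous.

For a classical solution, $f/G$ is continuous and tends to zero uniformly as $|v|\to\infty$, which suffices. For a mild solution, use $\langle v\rangle\le\langle v'\rangle\langle v'_*\rangle$ and (A3) of Appendix A to see that the gain term is rapidly decaying. It is then at most $CG$, so $X(t)$ is Lipschitz.

Suppose that $X(T)>1$. Put $X=\min\{2,X(T)\}$, and let $t_0>0$ be the first time at which $X(t_0)=X$.

If $f$ is classical, then $f=XG$ at some point $(t_0,x_0,v_0)$, and necessarily $v_0\in U$. At this point $\partial_tf\ge0$ and $\nabla_xf=0$, so $Q(f)\ge0$. This contradicts (14).

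If $f$ is mild, let $\bar\nu=\nu_f\int d\beta$. By (10), $\bar\nu\le C\langle v\rangle^\gamma$. Along almost every characteristic with $v\in U$, the function $g=f/G$ satisfies on $[0,t_0]$
$$g'\le\bar\nu(X-g)-\delta\langle v\rangle^\gamma\le\bar\nu\,(X-\delta/C-g).$$
Thus $g\le\max\{1,X-\delta/C\}<X$, which contradicts $X(t_0)=X$. ∎

A Gaussian is not an admissible barrier in Proposition 6, so we approximate it from above by
$$G(v)=N\langle v\rangle^{-q}\Big(1+\frac{a|v|^2}n\Big)^{-n},\qquad n\ge1.\tag{15}$$

*Proof of Theorem 3.* Take $q$, $R_1$, $a_1$ from Lemma 7 in the next section, and set
$$N=\max\Big\{1,\ eC_0\langle R_1\rangle^q,\ \sup_v\langle v\rangle^qe^{c_0-a_0|v|^2/2}\Big\},\qquad a=\min\Big\{\frac{a_0}2,\ \frac1{R_1^2},\ \frac{a_1}{4N^2}\Big\}.$$
Since $G\ge N\langle v\rangle^{-q}e^{-a|v|^2}$, we have $f_0\le G$, and $G\ge C_0$ for $|v|\le R_1$.

Let $U=\{G<C_0\}$. Outside $U$ we have $f\le C_0\le G$. On $U$ we have $|v|>R_1$ and $XG\le2C_0$ for $X\in[1,2]$. Lemma 7, applied to $XG$ and integrated against $d\beta$, gives (14).

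Hence $f\le G$ for every $n$. Letting $n\to\infty$ yields $f\le N\langle v\rangle^{-q}e^{-a|v|^2}$. ∎

## 4. A weighted estimate at a fixed deviation angle

**Lemma 7.** *Let $k>k_\gamma$. There are positive constants $q,R_1,a_1,c_1$, depending only on $d,\gamma,k,\rho_0,E_0,C_0$, with the following property. Let $G$ be given by (15), with $N\ge1$, $n\ge1$ and $0<a\le a_1N^{-2}$. Let $f=f(v)$ satisfy (9) and $0\le f\le G$. Then*
$$Q^+_\theta(f,f)(v)-\nu_f(v)G(v)\le-c_1\tau^2|v|^\gamma G(v)$$
*for every $\theta\in(0,\pi/2]$ and every $v$ such that $|v|\ge R_1$ and $G(v)\le2C_0$.*

*Proof.* We take $R_1\ge1$, $a_1\le1$ and
$$q\ge\max\{48(d+2),\ d+4+8(d+1)/k\}.$$
Constants $C$ are independent of $q$, while $C_q$ may depend on it. Neither depends on $N$, $n$, $a$ or $\theta$.

Write $G(v)=\mathcal G(|v|^2)$ and $\mathcal G=Ne^{-V}$, where
$$V(z)=\tfrac q2\log(1+z)+\psi(z),\qquad\psi(z)=n\log(1+az/n).$$
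The function $\psi$ is increasing and subadditive, and $\psi(z)\le az$. Moreover $V'>0$ is nonincreasing and $zV'(z)$ is nondecreasing, so $0\le-V''\le V'/z$.

Fix $v$ and set
$$y=|v|^2,\qquad\lambda=V'(y),\qquad m=\min\{1,\lambda y\tau^2\}.$$
Then
$$\frac q{4y}\le\lambda\le\frac q{2y}+a,\qquad\lambda y\ge1,\qquad m\ge\tau^2.\tag{16}$$
For $z\ge y/4$ we have $V'(z)\le4\lambda$ and $-V''(z)\le16\lambda^2$. Hence $\mathcal G''(z)\le32\lambda^2\mathcal G(z)$ for such $z$.

For $w\in\mathbb R^d$ and a unit vector $\omega\perp v-w$, put
$$\ell=\tau|v-w|,\qquad h=\ell\omega,\qquad r=\min\{|v|,|w|\}.$$
Since $v\cdot h=w\cdot h$, we have $|v\cdot h|\le r\ell$. Therefore
$$|v+h|^2\ge y_*:=y+\ell^2-2r\ell\ge\max\{y-|w|^2,\ (|v|-\ell)^2\}.\tag{17}$$
Expanding $\mathcal G$ around $y+\ell^2$ and using the symmetry $\omega\mapsto-\omega$, we get
$$\operatorname{Av}G(v+h)\le\mathcal G(y+\ell^2)+64\lambda^2r^2\ell^2\,\mathcal G(y_*)\qquad\text{if }y_*\ge y/4.\tag{18}$$

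Let $J$ be the part of $Q_\theta^+(f,f)(v)$ in which $|v'|\le|v|/8$. In the remaining part, bound $f(v')$ by $\tilde G(v')=G(v')1_{|v'|>|v|/8}$. Formula (A1) and (10) give
$$Q_\theta^+(f,f)(v)-\nu_f(v)G(v)\le J+G(v)\int\Phi(|v-w|)f(w)\,\Gamma(w)\,dw,\tag{19}$$
where
$$\Gamma(w)=(1+\tau^2)^{\frac{d+2}2}\,\frac{\operatorname{Av}\tilde G(v+h)}{G(v)}-1.$$

**Step 1: the term $J$.** We use (A2). There $z=v'$ satisfies $|z|\le|v|/8$, and $v_*'=v+h'$ with $h'\perp v-z$ and $|h'|=|v-z|/\tau\ge7|v|/(8\tau)$. Thus
$$|v'_*|^2=y+2z\cdot h'+|h'|^2\ge y+\tfrac57|h'|^2\ge y+\frac y{2\tau^2}.$$
It follows that
$$\frac{f(v'_*)}{G(v)}\le\Big(1+\frac1{4\tau^2}\Big)^{-q/2}\le(2\tau)^{d+4}\Big(\frac45\Big)^{\frac{q-d-4}2}.$$
Also $s_\theta^{-d}\Phi(|v-z|/s_\theta)\le C\tau^{-d-2}|v|^\gamma$ and $\int f\le E_0$. Hence
$$J\le C(4/5)^{q/2}\,\tau^2|v|^\gamma G(v).\tag{20}$$

**Step 2: small $w$.** We claim that
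$$\Gamma(w)\le-m/25\qquad\text{if }\lambda|w|^2\le2^{-11}.\tag{21}$$
For such $w$ we have $|w|^2\le2^{-11}y$, so $\tau^2y/2\le\ell^2\le2y$. Since $V'\ge\lambda/3$ on $[y,3y]$,
$$\mathcal G(y+z)\le e^{-\lambda z/3}\,\mathcal G(y)\qquad(0\le z\le2y).$$
Put $\xi=\lambda\ell^2$.

If $\xi\ge1$, then $2|w|\ell\le\ell^2/2$, and (17) gives $G(v+h)\le e^{-\xi/6}G(v)$.

If $\xi\le1$, note that $V'\le2\lambda$ on $[y/2,y]$, so $\mathcal G(y_*)\le e^{2\lambda|w|^2}\mathcal G(y)\le2\mathcal G(y)$. By (18),
$$\operatorname{Av}G(v+h)\le\big(e^{-\xi/3}+\xi/16\big)G(v)\le e^{-\xi/6}G(v).$$

In both cases, using $\lambda y\ge q/4\ge12(d+2)$,
$$1+\Gamma(w)\le\exp\Big(\frac{d+2}2\tau^2-\frac{\lambda y\tau^2}{12}\Big)\le e^{-\lambda y\tau^2/24}\le1-\frac m{25}.$$

**Step 3: arbitrary $w$.** We claim that
$$\Gamma(w)\le C_q\,m\,(1+\lambda|w|^2)\,e^{\psi(|w|^2)}.\tag{22}$$
Let $W=8^qe^{\psi(|w|^2)}$. By the subadditivity of $\psi$,
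$$\mathcal G(z)\le W\mathcal G(y)\qquad\text{if }z\ge\max\{y/64,\ y-|w|^2\}.$$
Together with (17), this gives $\Gamma\le CW$. So (22) holds if $m=1$. It also holds if $\ell>|v|/2$, because then
$$1\le8\tau^2(1+|w|^2/y)\le8m(1+\lambda|w|^2).$$

In the remaining case $m=\lambda y\tau^2$ and $y_*\ge y/4$. Since $r^2\ell^2\le4\tau^2y|w|^2$, inequality (18) yields
$$\operatorname{Av}G(v+h)\le\big(1+256\,Wm\lambda|w|^2\big)G(v).$$
As $(1+\tau^2)^{(d+2)/2}\le1+Cm$, the claim follows.

**Step 4: integration over the tail.** For $R\ge1$ let
$$S=|v|^{-\gamma}\int_{|w|>R}\Phi(|v-w|)f(w)(1+\lambda|w|^2)e^{\psi(|w|^2)}dw.$$

Where $a|w|^2>1$, we use
$$fe^\psi\le N\langle w\rangle^{-q},\qquad1+\lambda|w|^2\le q\langle w\rangle^2,\qquad1\le\sqrt a\,|w|.$$
By (10), this region contributes at most $C_qN\sqrt a\le C_q\sqrt{a_1}$.

Where $a|w|^2\le1$, (16) gives $(1+\lambda|w|^2)e^\psi\le C_q(1+|w|^2/y)$. We split this region into three parts.

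- The part $R<|w|\le|v|/2$ contributes at most $C_qR^{-k}$.
- The part $|v|/2<|w|\le2|v|$ carries mass at most $C|v|^{-k}$. If $\gamma\ge0$, it contributes at most $C_q|v|^{-k}$. If $\gamma<0$, then by (11) it contributes at most $C_q|v|^{-\gamma-k(1+\gamma/d)}$. This exponent is negative because $k>k_\gamma$.
- For $|w|>2|v|$ the integrand, including the factor $|v|^{-\gamma}$, is at most $C_qf(w)(|w|/|v|)^4$. Let $L=|v|^{k/8}$. The range $|w|\le L|v|$ contributes at most $C_qL^4|v|^{-k}=C_q|v|^{-k/2}$. Beyond it,
$$f(w)\le G(w)\le(\langle v\rangle/\langle w\rangle)^qG(v)\le C_q(|v|/|w|)^q,$$
by the hypothesis $G(v)\le2C_0$. This contributes at most $C_q|v|^dL^{d+4-q}\le C_q|v|^{-1}$.

Altogether, for some $\varepsilon=\varepsilon(d,\gamma,k)>0$,
$$S\le C_q\big(R^{-k}+R_1^{-\varepsilon}+\sqrt{a_1}\big),\tag{23}$$
with $C_q$ independent of $R$.

**Step 5: choice of the constants.** Suppose that
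$$E_0R^{-k}\le\rho_0/2,\qquad\Big(\frac q{2R_1^2}+a_1\Big)R^2\le2^{-11}.\tag{24}$$
Then the ball $|w|\le R$ carries mass at least $\rho_0/2$, and (21) holds on it. Its contribution to the integral in (19) is therefore at most $-3c_1m|v|^\gamma$, where $c_1>0$ depends only on $\gamma$ and $\rho_0$.

Fix $q$ so large that (20) gives $J\le c_1\tau^2|v|^\gamma G(v)$. Next choose $R$ large, and then $R_1$ large and $a_1$ small. We do this so that (24) holds and, by (22) and (23), the region $|w|>R$ contributes at most $c_1m|v|^\gamma$ to the integral in (19).

The right-hand side of (19) is then at most $c_1(\tau^2-2m)|v|^\gamma G(v)$. Since $m\ge\tau^2$, the lemma is proved. ∎

## 5. Uniform bounds in $L^\infty$

It remains to verify the condition $f\le C_0$, for which we use constant barriers. The splitting of angles below is similar to that of [AGT]. Case (iii) is a variant of Silvestre's estimate [Si], in a form that is stable under truncation of $b$.

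**Lemma 8.** *Let $f=f(v)\ge0$ satisfy (8) and one of the following:*

- *(i) $\gamma\ge0$, and $\int f\langle v\rangle^k\le E_k$ for some $k>\gamma$;*
- *(ii) $-2<\gamma<0$, $\int f\langle v\rangle^k\le E_k$ for all $k$, and (12) holds with $\mu=2$;*
- *(iii) $\gamma<0$, $\int f\langle v\rangle^k\le E_k$ for all $k$, (4) holds, and (12) holds for some $\mu\in\{0,2\}$ with $\mu<d$ and $-2s<\gamma+\mu\le0$.*

*For every sufficiently large $N_0$ there are $\theta_1,\delta>0$ such that, if $N_0\le N\le2N_0$ and $f\le N$, then*
$$\int_{\theta'}^{\pi/2}\big(Q^+_\theta(f,f)-N\nu_f\big)d\beta\le-\delta\langle v\rangle^\gamma\qquad(v\in\mathbb R^d,\ 0\le\theta'\le\theta_1).\tag{25}$$
*The constants depend on $f$ only through the bounds assumed.*

*Proof.* Let $D=2^{(d+2)/2}$ and $\mathcal D_\theta[g]=Q_\theta^+(g,f)-N\nu_g$. This expression is linear in $g$, and by (A3),
$$\mathcal D_\theta[g]\le D\tau^2N\nu_f\qquad(0\le g\le f).\tag{26}$$

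By (8), $\int f\log_+f\le C$. Hence $f^K=(f-K)_+$ has mass at most $C/\log K$ for $K>1$. We can therefore fix $K_0,R_0,r_0>0$ such that, for every $v$, the function
$$f_1(w)=\min\{f(w),K_0\}\,1_{|w|\le R_0}\,1_{|w-v|\ge r_0}$$
has mass at least $\rho_0/2$. On its support $|v-w|\simeq\langle v\rangle$, so
$$\nu_f(v)\ge\nu_{f_1}(v)\ge c\langle v\rangle^\gamma.\tag{27}$$

**A sufficient condition.** Fix $\theta_0>0$ so small that $\beta_0=\int_{\theta_0}^{\pi/2}d\beta$ is positive and $4D\int_0^{\theta_0}\tau^2d\beta\le\beta_0$. Suppose that at some point $v$,
$$\nu_{f^K}(v)\le\frac{\nu_f(v)}{4D},\qquad N\ge4Ks_{\theta_0}^{-d-2}.\tag{28}$$
Split the first argument of $Q_\theta^+$ as $\min\{f,K\}+f^K$. For $\theta\ge\theta_0$, (A3) gives
$$Q^+_\theta(f,f)\le s_{\theta_0}^{-d-2}K\nu_f+DN\nu_{f^K}\le\tfrac12N\nu_f.$$
Using (26) for $\theta<\theta_0$, we find that the left side of (25) is at most $-\frac14\beta_0N\nu_f$ whenever $\theta'\le\theta_0$. By (27), this proves (25) at $v$.

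**Cases (i) and (ii).** It suffices to show that $\langle v\rangle^{-\gamma}\nu_{f^K}\to0$ uniformly as $K\to\infty$. In case (i), Hölder's inequality gives
$$\langle v\rangle^{-\gamma}\nu_{f^K}\le C\int f^K\langle w\rangle^\gamma dw\le CE_k^{\gamma/k}\|f^K\|_{L^1}^{1-\gamma/k}.$$
In case (ii), let $p=|\gamma|/2<1$. Since $\langle v\rangle^2|v-w|^{-2}\le2\langle w\rangle^2(1+|v-w|^{-2})$, we have
$$\langle v\rangle^{-\gamma}\nu_{f^K}\le C(E_0+A)^p\Big(\int f^K\langle w\rangle^{\frac{2p}{1-p}}dw\Big)^{1-p}.$$
The last integral is at most $\|f^K\|_{L^1}^{1/2}E_{4p/(1-p)}^{1/2}$, which tends to zero.

**Case (iii).** Choose $\eta\in(0,1)$ such that
$$\xi=\frac{2s(1-\eta)+\gamma+\mu}{d-\mu}>0,$$
and fix $0<\varepsilon<\min\{\eta,\xi\}/(d+2)$. We take $N$ large.

Suppose first that $\langle v\rangle\ge N^\varepsilon$. Splitting the integral at $|w|=|v|/2$ and using (11),
$$\nu_{f^K}\le C|v|^\gamma\|f^K\|_{L^1}+CN^{-\gamma/d}\big(E_k|v|^{-k}\big)^{1+\gamma/d}.$$
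For $k$ large, depending on $\varepsilon$, the last term is at most $C|v|^{\gamma-1}$. So (28) holds for a fixed $K$ and all large $N$.

Suppose next that $\langle v\rangle\le N^\varepsilon$, and let $r=N^{-1/(d-\mu)}$. Splitting at $|v-w|=r$ and using (12),
$$\nu_f\le CNr^{d+\gamma}+Ar^{\gamma+\mu}\le Cr^{\gamma+\mu}.$$
Apply (A2) to $Q^+_\theta(f_1,f)$. The integrand vanishes unless $r_0\le|v-z|/\tau\le|v|+R_0$, and on this set $\Phi(|v-z|/s_\theta)\le r_0^\gamma$. By (12),
$$Q_\theta^+(f_1,f)\le C\tau^{-d}\int_{|z-v|\le\tau(|v|+R_0)}f\,dz\le C\tau^{\mu-d}\langle v\rangle^\mu.$$

For $\tau\ge\tau_*:=r^{1-\eta}$ this is at most $CN^{1-\eta+2\varepsilon}$. On the other hand, $N\nu_{f_1}\ge cN^{1-d\varepsilon}$ by (27). Hence $\mathcal D_\theta[f_1]\le-cN^{1-d\varepsilon}$ for these angles. By (4), they have $\beta$-measure at least $c\tau_*^{-2s}$.

Apply (26) to $f-f_1$ for these angles, and to $f$ for the others. If $\tan(\theta'/2)\le\tau_*$, the left side of (25) is at most
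$$CNr^{\gamma+\mu}-cN^{1-d\varepsilon}\tau_*^{-2s}=Nr^{\gamma+\mu}\big(C-cN^{\xi-d\varepsilon}\big)\le-1\le-\langle v\rangle^\gamma.$$
Finally, $\tau_*$ is bounded below for $N\le2N_0$, which determines $\theta_1$. ∎

*Proof of Theorem 4.* Let $0\le\gamma<2$. Lemma 8(i) applies with $k=2$. Proposition 6, with $U=\mathbb R^d$ and a large constant $G\equiv N_0\ge e^{c_0}$, gives $f\le N_0$. Theorem 3 with $k=2$ concludes this case.

For the kernels of Theorem 2(ii), that theorem gives $f\le N\langle v\rangle^{-p}$ with $p>d+k_\gamma+1$. Then (9) holds with $k=k_\gamma+1$, and Theorem 3 applies again. ∎

*Proof of Theorem 1.* Let $f^j$ be the approximate solutions of Appendix B, whose angular kernels are $b1_{\theta>1/j}$. They satisfy (8) uniformly in $j$ and $t$, and their initial data lie below a common Maxwellian.

**Cases (a)–(c).** Proposition 5 bounds all moments of $f^j$, uniformly in $j$ and $t$.

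In case (b), the regularized $\Phi$ satisfies $r|\Phi'|/\Phi\le|\gamma|<2\sqrt{d-2}$. Theorem 2(iii) then gives $I(f^j(t))\le I(f_0)$, so (12) holds with $\mu=2$.

Thus Lemma 8 applies: part (i) in case (a), part (ii) in case (b), and part (iii) with $\mu=0$ in case (c). Fix a large $N_0\ge e^{c_0}$, and take $\theta'=1/j\le\theta_1$. Proposition 6 gives $f^j\le N_0$ for all $t$.

By Theorem 3, $f^j\le e^{-a|v|^2+c}$ with $a$ and $c$ independent of $j$ and $t$. The limit constructed in Appendix B is the required solution.

**Case (d).** Let $F$ be the solution of Theorem 2(iv). We first treat a short time interval. Evaluating the equation for $f^j$ at a maximum point, and using (A3) and (11), we get
$$\frac d{dt}\|f^j\|_{L^\infty}\le C\|f^j\|_{L^\infty}^{1-\gamma/3}\quad\text{for a.a. }t,$$
with $C$ independent of $j$. So the $f^j$ are uniformly bounded on some interval $[0,T_0]$ with $T_0>0$. In particular they satisfy (12) with $\mu=2$ there.

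Proposition 5, Theorem 3 and Appendix B now produce a weak solution on $[0,T_0]$ with a Maxwellian upper bound. By Theorem 2(v), it coincides with $F$.

For $t\ge T_0$ the solution $F$ is classical and satisfies (8). Also $I(F(t))\le I(F(T_0))<\infty$ by Theorem 2(iii), so (12) holds with $\mu=2$. Proposition 5, with initial datum $F(T_0)$, bounds all moments uniformly in time.

Apply Lemma 8 with $\theta'=0$, using part (ii) if $\gamma>-2$ and part (iii) with $\mu=2$ otherwise. By Proposition 6, $F$ is bounded uniformly in time. Theorem 3 on $[T_0,T]$, with $T$ arbitrary, completes the proof. ∎

## Appendix A: Carleman's representation at a fixed angle

**Lemma 9.** *For measurable $F\ge0$, the integral $\int\Phi(|u|)\operatorname{Av}F(v'_*,v')\,dv_*$ equals both*
$$c_\theta^{-d}\int\Phi\Big(\frac{|v-w|}{c_\theta}\Big)\operatorname{Av}_{\omega\perp v-w}F\big(w,\ v+\tau|v-w|\omega\big)\,dw\tag{A1}$$
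*and*
$$s_\theta^{-d}\int\Phi\Big(\frac{|v-z|}{s_\theta}\Big)\operatorname{Av}_{\omega\perp v-z}F\big(v+\tau^{-1}|v-z|\omega,\ z\big)\,dz.\tag{A2}$$

*Proof.* Write $u=re$ with $|e|=1$. The pair $(e,\omega)$ is distributed according to the $O(d)$-invariant probability measure on orthonormal pairs. By the uniqueness of this measure, the same is true of
$$e_1=c_\theta e+s_\theta\omega,\qquad e_2=-s_\theta e+c_\theta\omega.$$
By (5), $v'_*=v-c_\theta re_1$ and $v'=v+s_\theta re_2$. Taking $(c_\theta r,e_1)$ as polar coordinates of $v-w$ gives (A1). Taking $(s_\theta r,e_2)$ as polar coordinates of $z-v$ gives (A2). ∎

By (10), it follows that for $f,g\ge0$,
$$Q_\theta^+(g,f)\le(1+\tau^2)^{\frac{d+2}2}\|f\|_{L^\infty}\,\nu_g,\qquad Q_\theta^+(g,f)\le s_\theta^{-d-2}\|g\|_{L^\infty}\,\nu_f.\tag{A3}$$
Formula (A1) also shows that $Q_\theta^+(f,f)-\nu_ff=O(\tau^2)$ at any point where a rapidly decaying $f$ is twice differentiable. Hence (6) converges absolutely for classical solutions.

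## Appendix B: Approximate solutions

Let $b_j=b1_{\theta>1/j}$, with $j$ large. If $\gamma>0$, let $f^j$ be the solution of Theorem 2(i) with kernel $|u|^\gamma b_j$ and datum $f_0$.

If $\gamma\le0$, use the kernel $\Phi b_j$ with $\kappa=1/j$. As datum take the convolution $f_0^j$ of $f_0$ with the centered Gaussian of variance $1/j$. This is a positive Schwartz function, and
$$I(f_0^j)\le I(f_0),\qquad f_0^j\le e^{c_0-a_0|v|^2/2}.$$
The collision operator is now a bounded bilinear map on $L^1$, so there is a unique global solution $f^j$. In the norms $\|\cdot\|_p$ of $L^1(\langle v\rangle^pdv)$ it satisfies
$$\|Q(g,h)\|_p\le C_{j,p}\big(\|g\|_p\|h\|_0+\|g\|_0\|h\|_p\big).$$
It commutes with translations, so Leibniz's rule holds. Gronwall's lemma and induction on the number of derivatives show that $f^j$ is $C^1$ in time with values in the Schwartz class. It is positive because $f^j\ge e^{-C_jt}f_0^j$.

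In both cases $f^j$ conserves mass, momentum and energy, has nonincreasing entropy, and satisfies (7).

Suppose now that $f^j\le M$ on some time interval, for a fixed Maxwellian $M$. By (7), the functions $t\mapsto\int f^j\varphi\,dv$ are uniformly Lipschitz for each $\varphi\in C_c^2$. Along a subsequence, $f^j(t)$ therefore converges weakly-$*$ in $L^\infty$ to some $f(t)\le M$, for every $t$. The tensor products $f^j(t)\otimes f^j(t)$ converge weakly-$*$ as well.

The kernels $\Phi(|u|)\int_{\theta>1/j}\Delta_\theta\varphi\,d\beta$ converge almost everywhere. They are dominated by $C|u|^{2+\gamma}$, which is integrable against $M\otimes M$. Hence (7) and the conservation laws pass to the limit, and $f$ is a weak solution with datum $f_0$.
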